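\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[left=2cm,top=2.5cm,right=2cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{definition}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\R^n}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{An interaction monotonicity formula and the optimal fractional regularity of tangent planes to stationary varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
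\maketitle

\begin{abstract}
We determine how much fractional differentiability, in the $L^2$ sense, the tangent plane of a stationary $m$-varifold has when only its mass is controlled. In every dimension and codimension it has half a derivative in the scale $B^{s}_{2,\infty}$. Thus it lies in $H^s$ for all $s<1/2$, and in general not in $H^{1/2}$. No integrality, rectifiability, stability or lower density bound is assumed, and the constant depends on $m$ alone. As a consequence, the blow-ups of any stationary varifold converge to a multiple of a plane outside a set of Hausdorff dimension at most $m-1$, which is also optimal. Both results come from a new monotonicity formula for a double integral over the varifold.
\end{abstract}

\section{Introduction}

Stationary varifolds are the standard weak notion of minimal submanifold. They arise as limits of smooth minimal submanifolds, in min-max constructions and as concentration sets of phase transition models. In these situations the available information is often just a bound on the mass. One would therefore like to know what such a bound says about the variation of the tangent plane.

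A varifold $V$ is a measure on pairs $(x,P)$ formed by a point and an $m$-plane. Its support need not carry a usable differentiable structure, so it is natural to measure this variation by the nonlocal quantity
\begin{equation}\label{eq:seminorm}
[V]_{s,A}^2:=\iint_{x,y\in A}\frac{|P-Q|^2}{|x-y|^{m+2s}}\,dV(x,P)\,dV(y,Q).
\end{equation}
For a submanifold, this is the square of the Gagliardo $H^s$ seminorm of the Gauss map, taken with the ambient distance. Two crossing planes have $[V]_{1/2,A}=\infty$ on a ball $A$ around a common point, and they lack a tangent plane along a set of dimension $m-1$. We ask whether a stationary varifold can be worse than this example in either respect, and we prove that it cannot.

\subsection{Motivation and literature review}

Allard \cite{Allard} proved that a stationary varifold is rectifiable where its density is positive. Hence it has a tangent plane at $\Hh^m$-almost every such point. His regularity theorem gives estimates near a plane of multiplicity one. It does not apply near a plane of higher multiplicity, where sheets may cross, branch or be joined by small necks. This is a central difficulty in the classical problems on the size of the singular set and the uniqueness of tangent cones; see \cite{DeLellis}. The one-dimensional case with density bounded below was analysed in \cite{AA}. For general real multiplicities, tangent varifolds need not be unique \cite{Kolar}.

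One line of work concerns the behaviour at almost every point. It includes the decay of the tilt-excess of integral varifolds \cite{Brakke,Schatzle,KM} and higher order rectifiability \cite{Menne,Santilli,BDF}. These theorems give high rates of decay, with constants that depend on the point, outside a set of measure zero.

The closest uniform estimates are those of quantitative stratification \cite{CN,NV}, which refines the stratification of Federer and Almgren (see \cite{White}). For integral varifolds, Naber and Valtorta \cite{NV} cover by $C_\e r^{1-m}$ balls of radius $r$ the set of points at which the varifold is $\e$-far from a plane at \emph{every} scale between $r$ and $1$. This does not count necks of size $r$ lying inside a larger, almost flat ball. Moreover, stratification produces \emph{some} flat tangent cone outside a set of dimension $m-1$, but does not prevent that plane from turning as the scale decreases.

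Several ideas that we use are well known elsewhere. Testing a divergence-free stress tensor against a convolution of the solution itself is the mechanism of the interaction Morawetz estimates \cite{CKSTT}. The sign obtained from the Fourier transform is in the spirit of compensated compactness \cite{Tartar}, and monotonicity of a transversality functional under Gaussian smoothing goes back to \cite{BCT}. Determinant inequalities for divergence-free tensors are studied in \cite{Serre}. A planar inequality of this type, due to Alberti, is close to our estimate for curves in the plane; for applications of such ideas to anisotropic varifolds see \cite{DPP,FT}. Finally, the quantities in Proposition \ref{prop:positive} are built from the distributions with which Hutchinson \cite{Hutchinson} defined the curvature of a varifold.

\subsection{Main contributions and organization of the paper}

Our results hold for all $1\le m<n$.
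\begin{enumerate}[(i)]
\item We find an explicit function $\Omega(P,Q)$, comparable to $|P-Q|^2$, such that
\[
r\longmapsto \frac1{r^{m+1}}\iint e^{-|x-y|^2/2r^2}\,\Omega(P,Q)\,dV(x,P)\,dV(y,Q)
\]
is nondecreasing up to first variation terms (Theorem \ref{th:monotonicity}). The power of $r$ is one more than in the classical monotonicity formula.
\item Every $m$-varifold that is stationary in $B_2\subset\Rn$ and has mass $M$ satisfies
\begin{equation}\label{eq:main}
\iint_{x,y\in B_1,\ |x-y|<r}|P-Q|^2\,dV(x,P)\,dV(y,Q)\le C(m)\,M^2\,r^{m+1}
\end{equation}
for all $r>0$ (Theorem \ref{th:main}). Hence $[V]_{s,B_1}\le C(m,s)M$ for $s<1/2$. The exponents are optimal, for $m\geq2$ even among smooth embedded minimal hypersurfaces.
\item For varifolds with finite first variation and bounded density ratios we obtain the same estimate with a logarithmic loss, and an interpolation inequality for all $s<1/2$ (Theorem \ref{th:interpolation}).
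\item We bound the number of tilted balls at a single scale, with explicit dependence on the tilt and no hypothesis on the other scales (Corollary \ref{cor:packing}).
\item A stationary varifold has a unique tangent varifold, which is a multiple of a plane, outside a set of Hausdorff dimension at most $m-1$ (Theorem \ref{th:tangent}).
\end{enumerate}

Item (v) is the first order form of the assertion that singularities have codimension at least one. We do not prove smoothness, and we claim no novelty for (v) in a class of integral varifolds where smoothness off a set of dimension $m-1$ is available. In our generality smoothness fails: a sum, with summable weights, of a dense sequence of affine planes is stationary and has no regular point. To our knowledge, \eqref{eq:main} is new in arbitrary dimension and codimension even for smooth minimal submanifolds.

\medskip
{\bf Organization of the paper.} Section \ref{se:prelim} fixes notation and introduces the kernels. Section \ref{se:calculus} contains two Green identities and a positivity result, from which the monotonicity formula is derived in Section \ref{se:monotonicity}. The fractional estimates are proved in Section \ref{se:regularity}, and their pointwise consequences in Section \ref{se:tangent}. After the conclusions, an appendix collects two elementary lemmas.

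\section{Preliminaries}\label{se:prelim}

\subsection{Notation}

Balls $B(x,r)$ are open, $B_r=B(0,r)$, and $\omega_m$ is the volume of the unit ball of $\R^m$. Unless otherwise indicated, $C$ is a constant depending only on $m$. For matrices we write $A:B=\tr(A^TB)$, $|A|^2=A:A$, and $\|A\|$ for the operator norm. Also $u\otimes v=uv^T$. An $m$-plane through the origin is identified with the orthogonal projection $P$ onto it, and $P^\perp=I-P$. The set of such planes is $\mathbf G$. We use the Gaussians
\[
g_r(h)=e^{-|h|^2/2r^2}=\int_{\Rn}e^{i\xi\cdot h}\,d\gamma_r(\xi),
\]
where $\gamma_r$ is the centred Gaussian probability measure with covariance $r^{-2}I$.

\subsection{Varifolds}

We follow \cite{Allard} and \cite[Ch.\ 8]{Simon}. An $m$-varifold in an open set $U\subset\Rn$ is a Radon measure $V$ on $U\times\mathbf G$. Its weight $\mu$ is its projection onto $U$, and its first variation is
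\[
\delta V(X)=\int P:DX(x)\,dV(x,P),\qquad X\in C^1_c(U,\Rn).
\]
It is \emph{stationary} if $\delta V=0$. It has \emph{finite first variation} if $\delta V(X)=-\int X\cdot d\bH$ for a finite vector measure $\bH$, whose total variation we denote by $\|\bH\|$. When $V$ has compact support, $X$ need not be compactly supported. For $S\in\mathbf G$, $\bv(S)$ is the varifold of $S$ with multiplicity one. We abbreviate $dV(x,P)\,dV(y,Q)$ by $dV\,dV$.

The only result that we need from the theory is the classical monotonicity formula; see \cite[5.1]{Allard} or \cite[\S40]{Simon}.

\begin{theo}\label{th:classical}
If $V$ is stationary in $U$, $0<r<R$ and $B(x,R)\subset U$, then
\[
\frac{\mu(B(x,R))}{R^m}-\frac{\mu(B(x,r))}{r^m}=\int_{r\le|y-x|<R}\frac{|Q^\perp(y-x)|^2}{|y-x|^{m+2}}\,dV(y,Q).
\]
\end{theo}

In particular, the density $\Theta(x)=\lim_{r\to0}\mu(B(x,r))/(\omega_mr^m)$ exists and is finite at every $x\in U$. The blow-up $V_{x,r}$ is $r^{-m}$ times the image of $V$ under $(y,Q)\mapsto((y-x)/r,Q)$.

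\subsection{Kernels on pairs of planes}

Let $P,Q\in\mathbf G$. By the singular value decomposition there are orthonormal bases $u_1,\dots,u_m$ of $P$ and $v_1,\dots,v_m$ of $Q$ such that
\[
u_i\cdot v_j=c_i\delta_{ij},\qquad 0\le c_i\le1.
\]
The numbers $c_i$ are the cosines of the principal angles, and we put $s_i^2=1-c_i^2$. The spaces $E_i=\operatorname{span}\{u_i,v_i\}$ are mutually orthogonal. Their dimension is two if $s_i\neq0$ and one if $s_i=0$. Let $\Pi_i$ be the orthogonal projection onto $E_i$, and set
\[
p_i=\prod_{l\ne i}\frac{1+3c_l^2}{4}=\prod_{l\ne i}\Big(1-\frac34s_l^2\Big),\qquad \lambda_i=\frac43(1-p_i)\ge0 .
\]

\begin{definition}\label{de:kernels}
For $P,Q\in\mathbf G$ define the number $\Omega$ and the matrices $K$, $W$ by
\begin{align*}
\Omega(P,Q)&=\tfrac43\big(1-4^{-m}\det(I+3PQ)\big),\\
K(P,Q)&=4^{1-m}\det(I+3PQ)\,(I+3PQ)^{-1}PQ,\\
W(P,Q)&=(P-Q)^2+\tfrac43\big(PQ-K(P,Q)\big).
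\end{align*}
\end{definition}

\begin{lem}\label{le:formulas}
The functions $\Omega$, $K$ and $W$ are well defined and continuous. Moreover:
\begin{enumerate}[a)]
\item $\displaystyle\Omega=\frac43\Big(1-\prod_{l}\big(1-\tfrac34s_l^2\big)\Big)=s_i^2+\lambda_i\frac{1+3c_i^2}{4}$ for every $i$.
\item $\displaystyle K=\sum_ip_ic_i\,u_i\otimes v_i$ and $\displaystyle W=\sum_i\big(s_i^2\,\Pi_i+\lambda_ic_i\,u_i\otimes v_i\big)$.
\item $\|PQ^\perp\|^2\le\Omega\le\frac43$ and $2\,\Omega\le|P-Q|^2\le2m\,\Omega$.
\end{enumerate}
\end{lem}

\begin{proof}
On $E_i$ we have $P=u_i\otimes u_i$ and $Q=v_i\otimes v_i$, and both projections vanish on the orthogonal complement of $\bigoplus_i E_i$. Hence
\[
PQ=\sum_ic_i\,u_i\otimes v_i,\qquad (P-Q)^2=\sum_is_i^2\,\Pi_i,\qquad PQ^\perp=\sum_iu_i\otimes(u_i-c_iv_i).
\]
On $E_i$ the matrix $I+3PQ$ has determinant $1+3c_i^2$, and it maps $u_i$ to $(1+3c_i^2)u_i$. This gives its invertibility, part b), and the first formula in a). For the second,
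\[
\Omega=\tfrac43\big(1-p_i(1-\tfrac34s_i^2)\big)=\lambda_i+p_is_i^2=s_i^2+\lambda_i\big(1-\tfrac34s_i^2\big).
\]
By a), $\max_is_i^2\le\Omega\le\min\{\frac43,\sum_is_i^2\}$. Since $\|PQ^\perp\|^2=\max_is_i^2$ and $|P-Q|^2=2\sum_is_i^2$, part c) follows.
\end{proof}

\section{Nonlocal calculus on a varifold}\label{se:calculus}

The matrix $W$ is a combination of $(P-Q)^2$, $PQ$ and $K$. In this section we integrate each of them against $D^2g_r(x-y)$. The first two produce only first variation terms, and the third has a sign.

\subsection{Two Green identities}

\begin{prop}\label{prop:green}
Let $V$ be an $m$-varifold in $\Rn$ with compact support and finite first variation. Then, for every $r>0$,
\begin{align}
\iint(P-Q)^2:D^2g_r(x-y)\,dV\,dV&=-2\iint Q^\perp\nabla g_r(x-y)\cdot d\bH(x)\,dV(y,Q),\label{eq:green1}\\
\iint PQ:D^2g_r(x-y)\,dV\,dV&=-\iint Q\nabla g_r(x-y)\cdot d\bH(x)\,dV(y,Q)\notag\\
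&=-\iint g_r(x-y)\,d\bH(x)\cdot d\bH(y).\label{eq:green2}
\end{align}
\end{prop}

\begin{proof}
Fix $y$ and a matrix $A$. The field $X(x)=A\nabla g_r(x-y)$ has $P:DX=PA:D^2g_r(x-y)$. Therefore
\begin{equation}\label{eq:onevariable}
\int PA:D^2g_r(x-y)\,dV(x,P)=-\int A\nabla g_r(x-y)\cdot d\bH(x).
\end{equation}
We have $(P-Q)^2=PQ^\perp+QP^\perp$. As $D^2g_r$ is even, exchanging $(x,P)$ with $(y,Q)$ shows that the two summands contribute equally to \eqref{eq:green1}. Thus \eqref{eq:green1} follows by taking $A=Q^\perp$ in \eqref{eq:onevariable} and integrating in $(y,Q)$.

The choice $A=Q$ gives the first equality in \eqref{eq:green2}. For the second, test $\delta V$ with $y\mapsto g_r(x-y)e$, where $e\in\Rn$, to get $\int Q\nabla g_r(x-y)\,dV(y,Q)=\int g_r(x-y)\,d\bH(y)$.
\end{proof}

\subsection{A positive definite kernel}

The next result requires no assumption on the first variation.

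\begin{prop}\label{prop:positive}
For every $m$-varifold $V$ in $\Rn$ with compact support and every $r>0$,
\[
\iint K(P,Q):D^2g_r(x-y)\,dV\,dV\le0 .
\]
\end{prop}

\begin{proof}
For $J\subset\{1,\dots,m\}$ let $u_J$ and $v_J$ be the exterior products, in increasing order, of the vectors with indices in $J$, and let $c_J=\prod_{i\in J}c_i$. Let $\iota_\xi$ denote the interior product with $\xi\in\Rn$. For $1\le j\le m$ define
\[
\Phi_j(\xi,P)=\sum_{|J|=j}(\iota_\xi u_J)\otimes u_J\ \in\ \Lambda^{j-1}\Rn\otimes\Lambda^j\Rn .
\]
The tensor $\sum_{|J|=j}u_J\otimes u_J$ is the orthogonal projection of $\Lambda^j\Rn$ onto $\Lambda^jP$. Hence $\Phi_j(\xi,P)$ does not depend on the orthonormal basis of $P$. It is linear in $\xi$ and continuous in $P$.

Given $P$ and $Q$, we may therefore compute in the principal bases. There $\langle u_J,v_{J'}\rangle=c_J\delta_{JJ'}$ when $|J|=|J'|$. Also $\iota_\xi u_J=\sum_{i\in J}\pm(\xi\cdot u_i)u_{J\setminus\{i\}}$, with the same signs in $\iota_\xi v_J$. It follows that
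\[
\langle\Phi_j(\xi,P),\Phi_j(\xi,Q)\rangle=\sum_{|J|=j}c_J\langle\iota_\xi u_J,\iota_\xi v_J\rangle
=\sum_{i=1}^mc_i(\xi\cdot u_i)(\xi\cdot v_i)\sum_{|L|=j-1,\ i\notin L}c_L^2 .
\]
Since $p_i=4^{1-m}\sum_{L\not\ni i}3^{|L|}c_L^2$, Lemma \ref{le:formulas} b) gives
\[
\xi\cdot K(P,Q)\xi=4^{1-m}\sum_{j=1}^m3^{j-1}\langle\Phi_j(\xi,P),\Phi_j(\xi,Q)\rangle .
\]
Finally $D^2g_r(h)=-\int\xi\otimes\xi\,e^{i\xi\cdot h}\,d\gamma_r(\xi)$. By Fubini's theorem,
\[
\iint K:D^2g_r(x-y)\,dV\,dV=-4^{1-m}\sum_{j=1}^m3^{j-1}\int\Big|\int e^{i\xi\cdot x}\,\Phi_j(\xi,P)\,dV(x,P)\Big|^2d\gamma_r(\xi)\le0 .\qedhere
\]
\end{proof}

\section{The interaction monotonicity formula}\label{se:monotonicity}

For an $m$-varifold $V$ in $\Rn$ with compact support, set
\[
\I(r)=\frac1{r^{m+1}}\iint g_r(x-y)\,\Omega(P,Q)\,dV\,dV .
\]
This is a smooth function of $r>0$.

\begin{theo}[\textbf{Interaction monotonicity}]\label{th:monotonicity}
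Let $V$ have compact support and finite first variation. Then, for every $r>0$,
\begin{equation}\label{eq:monotonicity}
r^m\,\I'(r)\ge-2\iint Q^\perp\nabla g_r(x-y)\cdot d\bH(x)\,dV(y,Q)-\frac43\iint g_r(x-y)\,d\bH(x)\cdot d\bH(y).
\end{equation}
\end{theo}

For the proof we need to know that the trace of $W$ is at least $m+1$ times the largest eigenvalue of its symmetric part. This is the origin of the exponent $m+1$.

\begin{lem}\label{le:algebra}
For all $P,Q\in\mathbf G$:
\begin{enumerate}[a)]
\item $h\cdot W(P,Q)h\le\Omega(P,Q)\,|h|^2$ for every $h\in\Rn$.
\item $\tr W(P,Q)\ge(m+1)\,\Omega(P,Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Part a).} We have
\[
(h\cdot u_i)(h\cdot v_i)\le\frac14\big(h\cdot(u_i+v_i)\big)^2\le\frac{1+c_i}2\,|\Pi_ih|^2,
\qquad
\frac{1+3c_i^2}4-\frac{c_i(1+c_i)}2=\frac{(1-c_i)^2}4\ge0 .
\]
Since $\lambda_i\ge0$ and $c_i\ge0$, Lemma \ref{le:formulas} yields
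\[
h\cdot Wh\le\sum_i\Big(s_i^2+\lambda_i\frac{1+3c_i^2}4\Big)|\Pi_ih|^2=\Omega\sum_i|\Pi_ih|^2\le\Omega\,|h|^2 .
\]

\emph{Part b).} Observe that $s_i^2\tr\Pi_i=2s_i^2$, also when $s_i=0$. By Lemma \ref{le:formulas} and the identity $c_i^2=\frac14(1+3c_i^2)-\frac14s_i^2$,
\[
\tr W=\sum_i\big(2s_i^2+\lambda_ic_i^2\big)=m\,\Omega+\sum_is_i^2\Big(1-\frac{\lambda_i}4\Big)=m\,\Omega+\sum_is_i^2\,\frac{2+p_i}3 .
\]
Lemma \ref{le:probability} with $t_i=\frac34s_i^2$ shows that the last sum is at least $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:monotonicity}]
Lemma \ref{le:algebra} gives the pointwise inequality
\[
r^m\frac{\partial}{\partial r}\Big(\frac{g_r(h)}{r^{m+1}}\Big)\,\Omega
=\frac{g_r(h)}{r^2}\Big(\frac{|h|^2}{r^2}-(m+1)\Big)\Omega
\ge\frac{g_r(h)}{r^2}\Big(\frac{h\cdot Wh}{r^2}-\tr W\Big)=W:D^2g_r(h).
\]
Put $h=x-y$ and integrate. By the definition of $W$,
\[
r^m\,\I'(r)\ge\iint\Big((P-Q)^2+\frac43PQ-\frac43K\Big):D^2g_r(x-y)\,dV\,dV .
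\]
The contribution of $-\frac43K$ is nonnegative by Proposition \ref{prop:positive}. The other two terms are computed in Proposition \ref{prop:green}.
\end{proof}

\begin{rem}
If $m=1$ or $n=m+1$, at most one principal angle is nonzero and $\Omega=\frac12|P-Q|^2$. In general the choice of the weight matters. With $\tau^{-1}\big(1-\prod_i(1-\tau s_i^2)\big)$ in place of $\Omega$, the argument for a) requires $\tau\le\frac34$, and the one for b) requires $\tau\ge\frac23$. The weight $\frac12|P-Q|^2$ is the limit $\tau\to0$, which lies outside this range.
\end{rem}

\section{Fractional regularity of the tangent plane}\label{se:regularity}

For $A\subset\Rn$ let
\[
E_A(r)=\iint_{x,y\in A,\ |x-y|<r}|P-Q|^2\,dV\,dV .
\]
Tonelli's theorem relates this quantity to \eqref{eq:seminorm}:
\begin{equation}\label{eq:layer}
[V]_{s,A}^2=(m+2s)\int_0^\infty\frac{E_A(r)}{r^{m+1+2s}}\,dr .
\end{equation}

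\subsection{Stationary varifolds}

\begin{theo}\label{th:main}
Let $V$ be a stationary $m$-varifold in $B_2\subset\Rn$ with $M=\mu(B_2)<\infty$. Then
\[
E_{B_1}(r)\le CM^2r^{m+1}\quad\text{for all }r>0,\qquad
[V]^2_{s,B_1}\le\frac{CM^2}{1-2s}\quad\text{for all }0<s<\frac12,
\]
where $C$ depends only on $m$.
\end{theo}

\begin{proof}
Assume $M>0$. Take $\eta\in C_c^\infty(B_{3/2})$ with $0\le\eta\le1$, $\eta=1$ on $B_1$ and $|\nabla\eta|\le4$. We apply Theorem \ref{th:monotonicity} to the varifold $\eta^2V$. In this proof, $\I$ and $\bH$ refer to that varifold. Testing the stationarity of $V$ with $\eta^2X$ shows that
\[
\int X\cdot d\bH=\int2\eta(x)\,X(x)\cdot P\nabla\eta(x)\,dV(x,P).
\]
By Theorem \ref{th:classical}, $\mu(B(x,\rho)\cap B_2)\le2^mM\rho^m$ for $x\in B_{3/2}$ and $\rho\le\frac12$. The same bound is trivial for $\rho>\frac12$. Hence Lemma \ref{le:gaussian} gives
\begin{equation}\label{eq:pairs}
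\iint_{x,y\in B_{3/2}}\Big(1+\frac{|x-y|^2}{r^2}\Big)g_r(x-y)\,d\mu(x)\,d\mu(y)\le CM^2r^m .
\end{equation}
Thus the last integral in \eqref{eq:monotonicity} is at most $CM^2r^m$ in absolute value.

For the first integral we use that $\bH$ is tangential. By Lemma \ref{le:formulas} c),
\[
|Q^\perp\nabla g_r(x-y)\cdot P\nabla\eta(x)|\le4\,\Omega(P,Q)^{1/2}\,\frac{|x-y|}{r^2}\,g_r(x-y).
\]
By the Cauchy--Schwarz inequality and \eqref{eq:pairs}, the absolute value of that integral is at most
\begin{align*}
\frac8r\iint\eta(x)\eta(y)^2\,\Omega^{1/2}\,\frac{|x-y|}{r}\,g_r(x-y)\,dV\,dV
&\le\frac Cr\big(r^{m+1}\I(r)\big)^{1/2}\big(M^2r^m\big)^{1/2}\\
&=CMr^{m-1/2}\,\I(r)^{1/2}.
\end{align*}
We conclude that
\[
\I'(r)\ge-CMr^{-1/2}\,\I(r)^{1/2}-CM^2 .
\]
Therefore $F=(\I+M^2)^{1/2}$ satisfies $F'(r)\ge-CMr^{-1/2}$ on $(0,1]$. Since $\I(1)\le\frac43M^2$, integration from $r$ to $1$ gives $\I(r)\le CM^2$ for $r\le1$.

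Now $g_r(h)\ge e^{-1/2}$ for $|h|<r$, and $|P-Q|^2\le2m\,\Omega$. This proves the first estimate for $r\le1$. For $r>1$ it follows from $E_{B_1}(r)\le2mM^2$. The second estimate follows from \eqref{eq:layer}, using the first on $(0,1)$ and this trivial bound on $(1,\infty)$.
\end{proof}

\begin{rem}[\textbf{Optimality}]\label{rem:sharp}
Let $S_1,S_2\in\mathbf G$ meet at a right angle along a subspace $L$ of dimension $m-1$, and let $V=\bv(S_1)+\bv(S_2)$. For $r<\frac12$, the points of $S_1\cap B_{1/2}$ within distance $r/2$ of $L$ have measure comparable to $r$. Each of them is within distance $r$ of all the points of a disc of radius $r/2$ in $S_2\cap B_1$. Hence $E_{B_1}(r)\ge r^{m+1}/C$, and $[V]_{1/2,B_1}=\infty$ by \eqref{eq:layer}.

For $m\ge2$, this varifold is the limit of rescaled copies of the product of $\R^{m-2}$ with Scherk's singly periodic surface. Both $E_{B_1}(r)$ and $[V]_{s,B_1}$ are lower semicontinuous under varifold convergence. So the exponents in Theorem \ref{th:main} cannot be improved for smooth embedded minimal hypersurfaces either.
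\end{rem}

\subsection{Varifolds with finite first variation}

\begin{theo}\label{th:interpolation}
Let $V$ be an $m$-varifold in $\Rn$ with compact support, mass $M$ and finite first variation. Suppose that $\mu(B(x,\rho))\le D\rho^m$ for all $x\in\Rn$ and $\rho>0$. Then
\begin{equation}\label{eq:log}
E_{\Rn}(r)\le CD\,r^{m+1}\Big(\frac MR+\|\bH\|\log\frac Rr\Big),\qquad 0<r\le R,
\end{equation}
and, for $0<s<\frac12$,
\[
[V]_{s,\Rn}^2\le C(m,s)\,D\,M^{1-2s}\,\|\bH\|^{2s}.
\]
\end{theo}

\begin{proof}
Lemma \ref{le:gaussian} gives $\I(R)\le CDM/R$ and $\int|\nabla g_r(x-y)|\,d\mu(y)\le CDr^{m-1}$ for every $x$. Write the last term of \eqref{eq:monotonicity} in the first of the two forms in \eqref{eq:green2}. We obtain $\I'(r)\ge-CD\|\bH\|/r$, and integration from $r$ to $R$ proves \eqref{eq:log}.

If $M>0$, then $\bH\ne0$, because $\delta V(X)=mM$ for $X(x)=x$. Take $R=M/\|\bH\|$. In \eqref{eq:layer} we use \eqref{eq:log} for $r\le R$, and $E_{\Rn}(r)\le2mDMr^m$ for $r>R$. Both ranges contribute at most $C(m,s)DMR^{-2s}$.
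\end{proof}

\section{Tangent planes outside a set of codimension one}\label{se:tangent}

We measure the tilt of $V$ in a ball by
\[
\osc(x,r)=\frac1{r^{2m}}\iint_{y,z\in B(x,r)}|P-Q|^2\,dV(y,P)\,dV(z,Q).
\]
This controls the usual tilt-excess. Indeed, if $\mu(B(x,r))>0$, averaging in $(z,Q)$ gives a plane $S\in\mathbf G$ with
\begin{equation}\label{eq:tilt}
\frac1{r^m}\int_{y\in B(x,r)}|P-S|^2\,dV(y,P)\le\frac{r^m}{\mu(B(x,r))}\osc(x,r).
\end{equation}

\begin{cor}\label{cor:packing}
Let $V$ be as in Theorem \ref{th:main}, $0<r\le\frac12$ and $\e>0$.
\begin{enumerate}[a)]
\item If the balls $B(x_i,r)$ are disjoint and $x_i\in B_{1/2}$, then $\sum_i\osc(x_i,r)\le CM^2r^{1-m}$.
\item The set $\{x\in B_{1/2}:\osc(x,r)\ge\e\}$ can be covered by at most $CM^2\e^{-1}r^{1-m}$ balls of radius $2r$.
\end{enumerate}
\end{cor}

\begin{proof}
The sets $B(x_i,r)\times B(x_i,r)$ are disjoint, so $\sum_i\osc(x_i,r)\le r^{-2m}E_{B_1}(2r)$. This and Theorem \ref{th:main} prove a). For b), apply a) to a maximal family of points of the set with mutual distances at least $2r$.
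\end{proof}

\begin{theo}\label{th:tangent}
Let $V$ be a stationary $m$-varifold in an open set $U\subset\Rn$.
\begin{enumerate}[a)]
\item For each $\alpha\in(0,1)$ there is a set $Z_\alpha\subset U$ of Hausdorff dimension at most $m-1+\alpha$ with the following property. If $x\in U\setminus Z_\alpha$ and $\Theta(x)>0$, there is $S_x\in\mathbf G$ such that
\begin{equation}\label{eq:decay}
\frac1{r^m}\int_{y\in B(x,r)}|P-S_x|^2\,dV(y,P)=O(r^\alpha)\qquad\text{as }r\to0 .
\end{equation}
\item There is a set $Z\subset U$ of Hausdorff dimension at most $m-1$ such that, for every $x\in U\setminus Z$, the blow-ups $V_{x,r}$ converge as $r\to0$ to $\Theta(x)\,\bv(S_x)$ for some $S_x\in\mathbf G$.
\end{enumerate}
\end{theo}

\begin{proof}
By a countable covering and rescaling, it suffices to treat the points of $B_{1/2}$ when $V$ is as in Theorem \ref{th:main}.

\emph{Part a).} Let $r_j=2^{-j}$ and
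\[
A_j=\{x\in B_{1/2}:\osc(x,r_j)\ge r_j^\alpha\},\qquad Z_\alpha=\bigcap_{k\ge1}\bigcup_{j\ge k}A_j .
\]
By Corollary \ref{cor:packing}, $A_j$ is covered by at most $CM^2r_j^{1-m-\alpha}$ balls of radius $2r_j$. For $\beta>m-1+\alpha$ the series $\sum_jr_j^{\beta+1-m-\alpha}$ converges, so $\Hh^\beta(Z_\alpha)=0$.

Let $x\in B_{1/2}\setminus Z_\alpha$ with $\Theta(x)>0$. By Theorem \ref{th:classical}, $\mu(B(x,r_j))\ge\omega_m\Theta(x)r_j^m$. For all large $j$, \eqref{eq:tilt} provides planes $S_j$ with
\[
\int_{y\in B(x,r_j)}|P-S_j|^2\,dV(y,P)\le C_x\,r_j^{m+\alpha},
\]
where $C_x$ does not depend on $j$. Integrating $|S_j-S_{j+1}|^2\le2|P-S_j|^2+2|P-S_{j+1}|^2$ over $B(x,r_{j+1})$, we find $|S_j-S_{j+1}|\le C_xr_j^{\alpha/2}$. Hence $S_j$ converges to some $S_x\in\mathbf G$, and $|S_j-S_x|\le C_xr_j^{\alpha/2}$. This proves \eqref{eq:decay} along the radii $r_j$, and so for all small $r$.

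\emph{Part b).} Let $Z=\bigcap_{k\ge2}Z_{1/k}$, which has dimension at most $m-1$, and let $x\in B_{1/2}\setminus Z$. If $\Theta(x)=0$, then $V_{x,r}\to0$ and any plane will do. Otherwise \eqref{eq:decay} holds for some $\alpha>0$.

The blow-ups have locally uniformly bounded mass, so it is enough to identify each subsequential limit $T$. Such a limit is stationary in $\Rn$, and its weight $\nu$ satisfies $\nu(B_R)=\omega_m\Theta(x)R^m$ for all $R>0$. By \eqref{eq:decay}, $Q=S_x$ for $T$-almost every $(y,Q)$. Theorem \ref{th:classical}, applied to $T$ at the origin, then gives $S_x^\perp y=0$ for $\nu$-almost every $y$. So $\nu$ is supported in $S_x$.

Testing $\delta T=0$ with $\varphi e$, where $e\in S_x$ and $\varphi\in C^1_c(\Rn)$, gives $\int e\cdot\nabla\varphi\,d\nu=0$. Thus $\nu$ is invariant under translations along $S_x$, and it is a multiple of Lebesgue measure on $S_x$. The value of $\nu(B_1)$ shows that $T=\Theta(x)\,\bv(S_x)$.
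\end{proof}

\begin{rem}
The dimension in b) is attained by the example in Remark \ref{rem:sharp}.
\end{rem}

\section{Conclusions}

A mass bound gives the tangent plane of a stationary varifold the same $L^2$ modulus of continuity as that of two crossing planes, in every dimension and codimension. The set where there is no tangent plane also has at most the dimension found in that example. Apart from the classical monotonicity formula, the argument uses only integration by parts, the positivity of the Fourier transform of a Gaussian, and two inequalities for principal angles.

Some natural questions are not answered here. Theorem \ref{th:tangent} says nothing about uniqueness of tangent varifolds at the points of $Z$. We do not know whether the logarithm in \eqref{eq:log} is needed. Nor do we know whether \eqref{eq:main} holds with $|P-Q|$ in place of $|P-Q|^2$, which would be an estimate of bounded variation type for the Gauss map.

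\appendix
\section{Auxiliary results}

The first lemma is used in Section \ref{se:monotonicity} and the second in Section \ref{se:regularity}.

\begin{lem}\label{le:probability}
If $t_1,\dots,t_m\in[0,1]$, then
\[
\frac23\sum_it_i+\frac13\sum_it_i\prod_{l\ne i}(1-t_l)\ \ge\ 1-\prod_i(1-t_i).
\]
\end{lem}

\begin{proof}
Consider independent events with probabilities $t_1,\dots,t_m$, and let $N$ be the number of them that occur. The claim is the expectation of the inequality $\frac23N+\frac13\mathbf 1_{\{N=1\}}\ge\mathbf 1_{\{N\ge1\}}$, which holds for every integer $N\ge0$.
\end{proof}

\begin{lem}\label{le:gaussian}
Let $\nu$ be a measure on $\Rn$ and let $x\in\Rn$ satisfy $\nu(B(x,\rho))\le D\rho^m$ for all $\rho>0$. Then, for all $r>0$,
\[
\int\Big(1+\frac{|x-y|^2}{r^2}\Big)g_r(x-y)\,d\nu(y)\le CDr^m .
\]
\end{lem}

\begin{proof}
The shell $kr\le|x-y|<(k+1)r$ contributes at most $2(k+1)^{m+2}e^{-k^2/2}Dr^m$. Sum over $k\ge0$.
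\end{proof}

\end{document}
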